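\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{ther}{Theorem}
\newtheorem{cor}[ther]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}
\newcommand{\rg}{\operatorname{rg}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Rank gradient and cost of K\"ahler groups]{Rank gradients of non-expanding towers and the cost of K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the rank gradient of a K\"ahler group along every chain of finite index normal subgroups without property $(\tau)$. It is positive exactly when the chain comes from a pencil over a hyperbolic orbisurface. This extends a theorem of Friedl and Vidussi on infinite cyclic covers. We then show that the analogous statement for arbitrary free measure preserving actions is false: the Bernoulli shift of every non-elementary hyperbolic group has cost greater than one. In particular, there are complex hyperbolic lattices without fixed price.
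\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$. A \emph{chain} in $G$ is a descending sequence $\{G_i\}$ of finite index normal subgroups whose index tends to infinity. Its intersection need not be trivial. Following Lackenby \cite{La05}, its \emph{rank gradient} is
\[ \rg(G,\{G_i\})=\lim_{i\to\infty}\frac{\rk(G_i)}{[G:G_i]}, \]
where $\rk$ is the least size of a generating set. The Cheeger constant $h(Q)$ of a finite quotient $Q$ of $G$ is the minimum of $|\partial A|/|A|$ over $A\subset Q$ with $0<|A|\le|Q|/2$, where $\partial A=\{(x,s)\in A\times S: xs\notin A\}$. The chain has \emph{property $(\tau)$} if $\inf_i h(G/G_i)>0$.

We are concerned with K\"ahler groups, that is, fundamental groups of compact K\"ahler manifolds. Friedl and Vidussi \cite{FV16} studied the rank gradient $\rg(G,\phi)$ of the cyclic covers defined by an epimorphism $\phi\colon G\to\Z$. They proved that it vanishes exactly when $\ker\phi$ is finitely generated. Their proof rests on the theorem of Napier and Ramachandran \cite{NR01} that otherwise $\phi$ factors through a pencil. For homology in place of rank, Li and Liu \cite{LL23} have treated abelian covers of quasi-projective varieties. At the other extreme, Gromov \cite{Gr89} showed that a K\"ahler group with positive first $L^2$-Betti number $b_1^{(2)}$ is commensurable to a surface group.

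We say that a chain \emph{comes from a pencil} if, for some $j$, there is an epimorphism $p\colon G_j\to\Gamma$ onto a cocompact Fuchsian group whose kernel is finitely generated and contained in every $G_i$. Our main result is the following.

\begin{ther}\label{thm:main}
Let $G$ be a K\"ahler group and $\{G_i\}$ a chain without property $(\tau)$. Then $\rg(G,\{G_i\})>0$ if and only if the chain comes from a pencil $p\colon G_j\to\Gamma$. In that case, if $\Gamma$ has signature $(g;m_1,\dots,m_r)$,
\begin{equation}\label{eq:formula}
\rg(G,\{G_i\})=\frac1{[G:G_j]}\Big(2g-2+r-\sum_{k\in I}\frac1{m_k}\Big),
\end{equation}
where $I$ is the set of $k$ such that the $k$-th elliptic generator has order $m_k$ in $\Gamma/p(G_i)$ for large $i$.
\end{ther}

We prove a uniform version, which applies to subgroups that are not nested (Theorem \ref{thm:uniform}). Here are some consequences.

\begin{cor}\label{cor:main}
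Let $G$ be a K\"ahler group.
\begin{enumerate}
\item The conclusion of Theorem \ref{thm:main} holds for every chain with $G/\bigcap G_i$ amenable. If an epimorphism $\phi\colon G\to\Z$ has infinitely generated kernel, then $\rg(G,\phi)$ is the positive integer $2g-2+r$ given by the pencil through which $\phi$ factors.
\item For a chain with trivial intersection and without property $(\tau)$, we have $\rg(G,\{G_i\})=b_1^{(2)}(G)$. This is zero unless $G$ is virtually the group of a closed hyperbolic surface.
\item Let $p$ be a prime, $G_1=G$ and $G_{i+1}=[G_i,G_i]G_i^p$. If $\inf_i\dim H_1(G_i;\mathbb F_p)/[G:G_i]>0$, then $\{G_i\}$ comes from a pencil.
\end{enumerate}
\end{cor}

One would like to dispense with the hypothesis on $(\tau)$. Ab\'ert and Nikolov \cite{AN12} showed that, for a chain with trivial intersection, $1+\rg(G,\{G_i\})$ is the cost of the free action of $G$ on $\varprojlim G/G_i$. Thus Corollary \ref{cor:main}(2) says that certain free actions have cost one unless $G$ is virtually a surface group. The strongest statement to hope for is that all free probability measure preserving actions do. This fails, already for cocompact lattices in $PU(2,1)$.

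\begin{ther}\label{thm:cost}
Let $G$ be a non-elementary hyperbolic group. Then the Bernoulli shift of $G$ on $\{\pm1\}^G$ has cost greater than one.
\end{ther}

Theorems \ref{thm:main} and \ref{thm:cost} together give K\"ahler groups with free actions of different costs, i.e.\ without fixed price. Theorem \ref{thm:cost} also shows that closed hyperbolic $3$-manifold groups and infinite hyperbolic Kazhdan groups do not have fixed price. The first group without fixed price was recently announced by OpenAI \cite{Op26}; it contains $\Z^2$, so it is not hyperbolic. Our proof combines graph shortening, used in \cite{Op26} following \cite{AO96}, with a theorem of Fr\k{a}czyk \cite{Fr25}, who suggested that it might lead to lower bounds for the cost of hyperbolic groups.

We do not decide whether Theorem \ref{thm:main} holds for \emph{chains} with property $(\tau)$. We do isolate an expansion condition under which a chain would be a counterexample.

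Section \ref{sec:rg} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}, and Section \ref{sec:cost} that of Theorem \ref{thm:cost}. Section \ref{sec:price} draws the consequences for fixed price. The Appendix proves the form of Fr\k{a}czyk's theorem that we use.

\section{Rank Gradient of Non-Expanding Chains}\label{sec:rg}

We need three lemmata. The first does not involve property $(\tau)$.

\begin{lemma}\label{lem:formula}
If a chain comes from a pencil, its rank gradient is given by \eqref{eq:formula} and is positive.
\end{lemma}

\begin{proof}
For $i\ge j$ put $\Gamma_i=p(G_i)$ and $n_i=[\Gamma:\Gamma_i]=[G_j:G_i]$. Then $0\le\rk(G_i)-\rk(\Gamma_i)\le\rk(\ker p)$. If $\Gamma_i$ has genus $g_i$ and $r_i$ cone points, its rank lies between $2g_i+r_i-2$ and $2g_i+r_i$ by \cite{PRZ75}. The order $e_k$ of the $k$-th elliptic generator in $\Gamma/\Gamma_i$ is constant for large $i$. Above the $k$-th cone point there are $n_i/e_k$ points, each of order $m_k/e_k$. Hence
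\[ 2g_i-2=n_i\Big(2g-2+\sum_k\big(1-\tfrac1{e_k}\big)\Big),\qquad r_i=n_i\sum_{k\notin I}\tfrac1{e_k}. \]
Adding these gives \eqref{eq:formula}. The bracket in \eqref{eq:formula} is at least $-\chi(\Gamma)>0$, where $\chi$ is the orbifold Euler characteristic.
\end{proof}

Let $H\le G$ have index $n$. A \emph{$\theta$-partition} of $H\backslash G$ is a partition into sets of size at most $\theta n$ such that at most $\theta n$ edges $(x,s)$ are \emph{cut}, meaning that $x$ and $xs$ lie in different parts. Related statements to the next one appear in \cite{AE12,AT20}.

\begin{lemma}\label{lem:partition}
For every $\theta>0$ there is $\eta>0$ such that every finite quotient $Q$ of $G$ with $h(Q)<\eta$ has a $\theta$-partition.
\end{lemma}

\begin{proof}
Choose an integer $m$ with $3(1/m+e^{-m/4})\le\theta^2$, and then $\eta\le1/(4m)$ with $6\eta m^2|S|\le\theta$. Let $n=|Q|$, and take $A\subset Q$ with $|A|\le n/2$ and $|\partial A|<\eta|A|$. Define a left invariant pseudometric on $Q$ by
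\[ \rho(x,y)=\frac1{|A|}\,\#\{q\in Q: qA\text{ contains exactly one of }x,y\}. \]
We have $\rho(x,xs)\le2\eta\le 1/(2m)$, and the mean of $\rho(1,\cdot)$ is $2(1-|A|/n)\ge1$. As the Cayley graph is connected, $\rho(1,\cdot)$ takes a value in each interval $[\frac km,\frac km+\frac1{2m}]$ with $0\le k<m$. This gives $m$ disjoint open balls of radius $1/(4m)$. By invariance, every such ball has at most $n/m$ points.

Select each $q\in Q$ independently with probability $1-e^{-m^2/|A|}$, and let $\{A_k\}$ be the partition generated by the selected sets $qA$. Two points $x,y$ lie in the same part with probability $e^{-m^2\rho(x,y)}$. So the expectation of $\sum|A_k|^2$ is at most $(1/m+e^{-m/4})n^2$, and that of the number of cut edges is at most $2\eta m^2|S|n$. With positive probability neither quantity exceeds three times its bound.
\end{proof}

From now on $G=\pi_1(X)$, where $(X,\omega)$ is a compact K\"ahler manifold of complex dimension $d$ with universal cover $\widetilde X$.

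\begin{lemma}\label{lem:finite}
For every $v>0$ there is a finite list of finitely generated subgroups of $G$ with the following property. If $F$ is a connected compact smooth complex hypersurface in a finite cover $X'$ of $X$, and $\int_F\omega^{d-1}\le v$, then the image of $\pi_1(F)$ in $G$ is conjugate to a group on the list.
\end{lemma}

\begin{proof}
We may assume $d\ge2$. Choose finitely many pairs of concentric coordinate balls $U_a\Subset U_a'$ such that the $U_a$ cover $X$. By Lelong's lower bound for the volume of analytic sets, there is $v_0>0$ such that $\int_O\omega^{d-1}\ge v_0$ for each closed complex hypersurface $O$ of $U'_a$ that meets $U_a$. Consider the components of the preimage of $U_a'$ in $F$ that meet the preimage of $U_a$. There are at most $v/v_0$ of them for each $a$, and together they cover $F$.

Let $\widetilde F$ be a component of the preimage of $F$ in $\widetilde X$. Its stabilizer $K$ in $\pi_1(X')$ is the image of $\pi_1(F)$. Choose one lift to $\widetilde F$ of each of the open sets above, so that the union $E$ of these lifts is connected. The diameter of $E$ in $\widetilde X$ is bounded in terms of $v$ and $X$. The $K$-translates of $E$ form an open cover of the connected space $\widetilde F$, so $K$ is generated by $\{k\in K:kE\cap E\ne\emptyset\}$. After translation by an element of $G$, the set $E$ lies in a fixed ball of $\widetilde X$. Hence a conjugate of $K$ is generated by a subset of a fixed finite set.
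\end{proof}

We will use the theorem of Gromov and Schoen \cite{GS92} in the following form; see \cite{Su03} for trees that are not locally finite, and \cite[Theorem 25]{Ni21} for this formulation.

\begin{theorem*}[Gromov--Schoen]
Let the fundamental group of a compact K\"ahler manifold $X'$ act minimally and without a fixed end on a tree that is neither a point nor a line. Then there is a holomorphic surjection with connected fibers $f\colon X'\to\Sigma$ onto a hyperbolic orbisurface, with cone points given by the multiple fibers, such that the kernel of $f_*\colon\pi_1(X')\to\pi_1^{orb}(\Sigma)$ acts trivially on the tree.
\end{theorem*}

Here $f_*$ is onto, and its kernel is the image of the fundamental group of a regular fiber \cite{Ca03}.

We can now prove the uniform version of the main theorem. The splitting in its proof follows \cite{La05,AJN11,AT20}. The Schwarz lemma is also behind the finiteness of the set of pencils on one manifold \cite{De08}; here it controls all finite covers at once.

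\begin{theorem}\label{thm:uniform}
Let $G$ be a K\"ahler group and $\eps>0$. There are $\eta>0$ and finitely generated subgroups $K_1,\dots,K_s\le G$ with the following property. Every finite index normal subgroup $H$ with
\[ \rk(H)\ge\eps[G:H]\qquad\text{and}\qquad h(G/H)<\eta \]
maps onto a cocompact Fuchsian group with kernel one of the $K_k$.
\end{theorem}

\begin{proof}
Fix a finite presentation of $G$ on $S$, and let $\Lambda$ be the sum of the squares of the lengths of its relators. Choose $0<\theta\le\eps/16$ with $(1+\Lambda+2|S|)\theta\le\eps/2$, and take $\eta$ from Lemma \ref{lem:partition}. Let $H$ be as in the statement, $n=[G:H]$, and let $\{A_k\}$ be a $\theta$-partition of $G/H$. Note that $\theta n\ge1$.

Let $P$ be the cover of the presentation complex corresponding to $H$. Let $W\subset P$ be the union of a spanning tree, the cut edges, and the closed $2$-cells that contain a cut edge. Let $W_k$ be the union of $W$ and the cells with all vertices in $A_k$. These connected subcomplexes cover $P$, and any two meet in $W$. Write $B$ and $H_k$ for the images of $\pi_1(W)$ and $\pi_1(W_k)$ in $H$. By van Kampen's theorem $H$ is the pushout of the $\pi_1(W_k)$ over $\pi_1(W)$. The universal property shows that $H$ is then also the free product of the $H_k$ amalgamated over $B$.

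Counting edges outside the spanning tree, we see that $\rk(B)\le(1+\Lambda)\theta n$, and that $H_k$ is generated by $B$ and at most $|S|\theta n$ further elements. If at most two of the $H_k$ differed from $B$, we would get $\rk(H)\le\eps n/2$. So at least three differ from $B$. Discard the others, and consider the Bass--Serre tree of the star of groups with center $B$ and extremities $H_k$. The central vertices have valence at least three. The group $H_k$ permutes the $[H_k:B]\ge2$ edges at its vertex transitively. Thus the action is minimal and fixes no end.

Apply the Gromov--Schoen theorem to the cover $X'$ with group $H$. We obtain $f\colon X'\to\Sigma$ and an epimorphism $H\to\Gamma=\pi_1^{orb}(\Sigma)$ whose kernel $K$ lies in $B$. If $\Sigma$ has genus $g$ and $r$ cone points, then $\rk(\Gamma)\le2g+r\le2|\chi(\Gamma)|+4$. Therefore
\[ \eps n\le\rk(B)+\rk(\Gamma)\le\tfrac12\eps n+2|\chi(\Gamma)|+4\theta n, \]
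and so $|\chi(\Gamma)|\ge\eps n/8$.

The map $f$ lifts to a holomorphic map from $\widetilde X$ to the unit disc. Apply the Schwarz lemma on the lifts of a fixed finite family of coordinate balls of $X$. It gives $f^*\omega_\Sigma\le C_0\,\omega$, where $\omega_\Sigma$ is the hyperbolic area form and $C_0$ depends only on $(X,\omega)$. For a regular fiber $F$ we get
\[ 2\pi|\chi(\Gamma)|\int_F\omega^{d-1}=\int_{X'}f^*\omega_\Sigma\wedge\omega^{d-1}\le C_0\,n\int_X\omega^d. \]
Hence $\int_F\omega^{d-1}$ is bounded independently of $H$. By Lemma \ref{lem:finite} a conjugate of $K$ belongs to a fixed finite list. As $H$ is normal in $G$, this conjugate is also the kernel of an epimorphism $H\to\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:formula} it remains to show that a chain with positive rank gradient and without $(\tau)$ comes from a pencil. The numbers $h(G/G_i)$ decrease to zero, so Theorem \ref{thm:uniform} applies to all large $i$ with the same $\eps$. One kernel $K$ occurs for infinitely many $i$, and is therefore contained in every $G_i$.
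\end{proof}

\begin{remark}
Finite generation of $\bigcap G_i$ is no longer the right criterion once the quotient is not cyclic. Let $\Gamma$ be a hyperbolic surface group, $\phi\colon\Gamma\to\Z$ an epimorphism and $\Gamma_i=\phi^{-1}(i!\,\Z)$. The chain $\{\Gamma_i\times\Gamma_i\}$ in $\Gamma\times\Gamma$ has infinitely generated intersection and rank gradient zero.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) A F\o lner set of $G/\bigcap G_i$ embeds in $G/G_i$ for large $i$, so the chain does not have $(\tau)$. If $\ker\phi$ is infinitely generated, then by \cite[Theorem 4.3]{NR01} the map $\phi$ factors through an epimorphism, with finitely generated kernel, onto a cocompact Fuchsian group. The ratio $(\rk(H)-1)/[G:H]$ does not increase on passing to finite index subgroups, so $\rg(G,\phi)$ is the rank gradient of the chain $\{\phi^{-1}(i!\,\Z)\}$. Elliptic elements map to zero in $\Z$, so \eqref{eq:formula} applies with $I=\emptyset$.

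(2) If the rank gradient is positive, then $G_j\cong\Gamma$ and $I=\{1,\dots,r\}$. Thus \eqref{eq:formula} equals $-\chi(\Gamma)/[G:G_j]=b_1^{(2)}(G)$. If it is zero, then $b_1^{(2)}(G)=\lim b_1(G_i)/[G:G_i]=0$ by \cite{Lu94}.

(3) Lackenby \cite{La10} proved that a finitely presented group satisfying this hypothesis has a normal subgroup $H$ of $p$-power index that maps onto a nonabelian free group. Take an epimorphism $\psi\colon H\to\Z$. The Schreier graphs of the subgroups $\psi^{-1}(p^k\Z)\le G$ have Cheeger constants tending to zero, and each of these subgroups contains some $G_i$. So the chain does not have $(\tau)$, and its rank gradient is positive.
\end{proof}

\section{Bernoulli Shifts of Hyperbolic Groups do not have Cost One}\label{sec:cost}

In this section $G$ is a non-elementary hyperbolic group acting freely, on the right, on a standard probability space $(\Omega,\mu)$ and preserving $\mu$. Null sets are ignored. Recall that the \emph{cost} of the action is the infimum of half the average degree over all measurable graphs on $\Omega$ whose components are the orbits \cite{Ga00}.

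Each orbit is a copy of $G$ with its word metric $d$. We write $N_r$ for closed $r$-neighborhoods, taken orbit by orbit, and $\beta_r$ for the size of a ball of radius $r$. The \emph{$D$-components} of a set are the components of the graph that joins two of its points when they are at distance at most $D$. Consider the following property of the action.

\medskip\noindent
\textbf{(S)} \emph{For all $D$ and $\eta>0$ there is $\rho>0$ such that every $A\subset\Omega$ with $\mu(A)\le\rho$ contains a set $A'$ with $\mu(A')\le\eta\mu(A)$ for which all $D$-components of $A\setminus A'$ are finite.}
\medskip

Fr\k{a}czyk \cite{Fr25} showed that Bernoulli shifts have this property; a proof is given in the Appendix. We will show that (S) forces the cost to exceed one.

We regard a geodesic $[x,y]$ as a sequence of vertices, and write $(x|y)_w$ for the Gromov product. Fix an integer $\delta\ge1$ such that geodesic triangles are $\delta$-slim and
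\[ (x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta,\qquad 0\le d(w,[x,y])-(x|y)_w\le\delta. \]
We use the standard local-to-global principle \cite[Chapter 3]{CDP90}:

\medskip\noindent
\textbf{(LG)} \emph{For each $b$ there are $L(b)$ and $\Delta(b)$ such that, if all $d(x_{i-1},x_i)\ge L(b)$ and all $(x_{i-1}|x_{i+1})_{x_i}\le b$, then $[x_0,x_m]$ and $\bigcup_{i=1}^m[x_{i-1},x_i]$ are at Hausdorff distance at most $\Delta(b)$.}
\medskip

Given positive integers $a$ and $D$, call a subset $Y$ of $G$ or of $\Omega$ \emph{closed} if it obeys the following rule. Whenever $x,y\in Y$ and $d(x,y)\le D$, every point $z$ on a geodesic from $x$ to $y$ with $d(z,x)\ge a$ and $d(z,y)\ge a$ lies in $Y$. Let $\cl(U)$ be the smallest closed set containing $U$.

The first lemma is a local analogue of the linear bound for the volume of hyperbolic polytopes in \cite{BE12}. It fixes the constant $a$ for the rest of the section.

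\begin{lemma}\label{lem:linear}
There is $a$ such that for every $D$ there is $M\ge1$ with $|\cl(F)|\le M|F|$ for all finite $F\subset G$.
\end{lemma}

\begin{proof}
By \cite{BS00} there is a quasi-isometric embedding $\iota$ of $G$ into a real hyperbolic space $\mathbb H^N$. Let $\lambda$ be a Lipschitz constant for $\iota$. By stability of quasi-geodesics there is $\kappa$ such that $\iota([x,y])\subset N_\kappa([\iota x,\iota y])$ for all geodesics of $G$. For compact convex $C\subset\mathbb H^N$ put $C^+=\iota^{-1}(N_{\kappa+1}(C))$. A segment with endpoints in $N_{\kappa+1}(C)$ lies in $N_1(C)$, except within a distance of its endpoints that depends only on $\kappa$. So we can choose $a$, independently of $C$ and $D$, such that every $C^+$ is closed.

Let $w(C)$ be the measure of the set of hyperplanes that meet $C$, for the invariant measure normalized so that $w$ of a segment is its length. A hyperplane that meets the convex hull of a connected set meets that set. Therefore
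\[ w(\operatorname{conv}(C\cup C'))\le w(C)+w(C')+d(C,C'). \]
Put $D'=\lambda D+2\kappa+2$. Start with the points of $\iota(F)$, and repeatedly replace two sets at distance at most $D'$ by the convex hull of their union. We end with at most $|F|$ convex sets $C_k$, pairwise more than $D'$ apart, with $\sum w(C_k)\le D'|F|$. The sets $C_k^+$ are more than $D$ apart, so their union is closed and contains $\cl(F)$. It remains to bound $|C^+|$ by a constant multiple of $w(C)+1$.

Let $P\subset C$ be a maximal set of points at mutual distance at least $5$, and fix $o\in P$. For $p\in P\setminus\{o\}$ consider the hyperplanes that cross the last unit segment of $[o,p]$ at an angle of at least $\pi/4$. They meet $C$, and their measure is a constant $w_0>0$. For such a hyperplane let $x$ be the crossing point and $y$ the foot of the perpendicular from $o$. In the right triangle $oyx$ we have $\tanh d(x,y)\le\cos(\pi/4)$, so $d(p,y)\le2$. The families belonging to different $p$ are thus disjoint, and $|P|\le1+w(C)/w_0$. Finally $\iota(C^+)\subset N_{\kappa+6}(P)$, and the preimages under $\iota$ of balls of radius $\kappa+6$ have bounded size.
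\end{proof}

\begin{lemma}\label{lem:sparse}
Assume \textup{(S)}. For every $D$ there is $\rho'>0$ such that $\mu(\cl(U))\le2M\mu(U)$ whenever $\mu(U)\le\rho'$.
\end{lemma}

\begin{proof}
Take $\rho$ from (S) with $\eta=1/(2M\beta_D)$, and put $\rho'=\rho/(2M\beta_D)$. Let $U_j$ be the result of $j$ rounds of the closing rule applied to $U_0=U$. Then $\mu(U_{j+1})\le\beta_D\mu(U_j)$. By induction it suffices to show that $\mu(U_j)\le\rho$ implies $\mu(U_j)\le2M\mu(U)$.

Apply (S) to $A=U_j$, and put $P=U\cup N_D(A')$. Let $F$ be a $D$-component of $A\setminus A'$. A point of $F\setminus P$ was produced from two points of an earlier round, both within distance $D$ of it. Neither lies in $A'$, so both lie in $F$. By induction on the round, $F\subset\cl(F\cap P)$, and so $|F|\le M|F\cap P|$. Integrating, and using $A'\subset P$, we get
\[ \mu(A)\le M\mu(P)\le M\mu(U)+\tfrac12\mu(A).\qedhere \]
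\end{proof}

\begin{lemma}\label{lem:qc}
There is an integer $c$ such that, for all large $D$, every $D$-component $C$ of a closed set satisfies $[x,y]\subset N_c(C)$ for all $x,y\in C$.
\end{lemma}

\begin{proof}
Join $x$ to $y$ by a sequence $x_0,\dots,x_m$ in $C$ with steps $l_i=d(x_{i-1},x_i)\le D$. Choose it to minimize first $m$ and then $\sum l_i^2$. Each $[x_{i-1},x_i]$ lies in $N_a(C)$, so we may assume $m\ge2$.

Put $k=a+3\delta$ and let $0<i<m$. By minimality $l_i+l_{i+1}>D$; say $l_i\ge l_{i+1}$. For large $D$, the point $z\in[x_{i-1},x_i]$ at distance $k$ from $x_i$ lies in $C$. If $l_i>l_{i+1}+k$, replacing $x_i$ by $z$ keeps the steps at most $D$ and lowers $\sum l_i^2$. The same happens if $(x_{i-1}|x_{i+1})_{x_i}\ge k$, for then $(z|x_{i+1})_{x_i}\ge k-\delta$ and $d(z,x_{i+1})\le l_{i+1}-k+2\delta$. Hence all steps are at least $D/2-k$, and all these Gromov products are less than $k$. By (LG) any integer $c\ge a+\Delta(k)$ will do.
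\end{proof}

We now prove Theorem \ref{thm:cost} in the following more general form.

\begin{theorem}\label{thm:S}
A free probability measure preserving action of a non-elementary hyperbolic group with property \textup{(S)} has cost greater than one.
\end{theorem}

\begin{proof}
The plan is as follows. A cheap graph of nearly minimal total length branches, or can be shortened, only over a small set. The closure of that set is still small by Lemma \ref{lem:sparse}, but hyperbolicity will force it to be coarsely dense.

Set
\[ r=c+\delta,\qquad q=r+2\delta+2,\qquad R=q+5\delta. \]
Fix an even $D$ for which Lemma \ref{lem:qc} holds and
\begin{equation}\label{eq:D}
D/2-q-2\delta>\max\{2\delta,L(2\delta)\}.
\end{equation}
Suppose that the cost is less than $1+\eps$. We will reach a contradiction for small $\eps$.

\smallskip\noindent\emph{Step 1: a nearly minimal network.}
A \emph{network} is a Borel graph $Z$, with loops and multiple edges allowed, together with a countable-to-one Borel map $z\mapsto\bar z$ from its vertices to $\Omega$. We require that adjacent vertices have images at distance at most one, and that the part of $Z$ over each orbit is nonempty and connected. Integrating counting measure on the fibers gives a measure $\nu$ on the vertices, for which the mass transport principle holds. The \emph{length} of $Z$ is $\frac12\int\deg\,d\nu$, which we require to be finite. Its \emph{excess} is $\frac12\int(\deg-2)\,d\nu$. Each component of a network is infinite, since a measurable set that meets every orbit meets it infinitely often.

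There is a network of excess at most $\eps$. Indeed, take a graph of cost less than $1+\eps$. Keep its edges of length at most $n$, and add the edges $(x,xs)$, $s\in S$, whose ends are then not connected. For large $n$ the cost is still less than $1+\eps$. Now subdivide the edges along geodesics.

Among the networks of excess at most $\eps$, choose $Z$ with length within $\eps$ of the infimum. Deleting the vertices of degree one preserves the excess, so they have measure at most $\eps$. Hence the vertices of degree at least three have measure at most $3\eps$. Let $V$ consist of all vertices of degree other than two, together with a set of measure at most $\eps$ that meets every component. Then $\nu(V)\le5\eps$. By mass transport no ray of vertices outside $V$ is attached to $V$, so $V$ cuts $Z$ into finite \emph{arcs}. Replace each arc by a geodesic between the images of its ends, or by one edge if these images coincide. This preserves the excess and does not increase the length.

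\smallskip\noindent\emph{Step 2: a small closed set with no shortcuts.}
For $Y\subset\Omega$, a \emph{$Y$-shortcut} is a simple path in $Z$ from a vertex $u$ to a vertex $v$, of length greater than $2\delta$, whose image lies in $N_r(Y)\cup N_R(\bar u)$, and such that
\[ d(\bar u,\bar v)\le2\delta,\qquad d(\bar u,Y)\ge q. \]
Put $U_0=\bar V$. Given $U_t$, let $Y_t=\cl(U_t)$. Among the points $\bar u$ at which a $Y_t$-shortcut starts, choose a maximal measurable set $E_t$ of points more than $2R$ apart. Choose measurably one shortcut for each point of $E_t$, and put $U_{t+1}=U_t\cup N_{2R}(E_t)$. Finally let $U=\bigcup U_t$ and $Y=\bigcup Y_t=\cl(U)$.

There is no $Y$-shortcut. Such a path would be a $Y_t$-shortcut for large $t$, and then $\bar u\in U_{t+1}\subset Y$.

\begin{claim}
$\sum_t\mu(E_t)\le\eps$.
\end{claim}

Call the first $2\delta+1$ edges of a chosen shortcut its \emph{head}. The image of a head chosen at time $t$ lies in $N_{2\delta+1}(\bar u)$, and so avoids $N_r(Y_t)$. In particular its vertices have degree two. Shortcuts chosen earlier lie over $N_r(Y_t)$, and the points of $E_t$ are more than $2R$ apart. So this head is disjoint from every other shortcut chosen at a time at most $t$. Moreover, the ends of a shortcut chosen at time $t$ do not lie on earlier heads, as those lie over $Y_t$.

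For all chosen shortcuts at once, delete the edges and interior vertices of the head, and attach a new path of length $2\delta$ from $u$ to $v$. The excess is unchanged and the length drops by $\sum\mu(E_t)$. To prove the claim we must check that the result is connected over each orbit.

It is enough to reconnect the ends of each head, and we do so by induction on $t$. From $u$ follow the new path to $v$, and then follow the shortcut backwards to the other end of the head. This last portion is a simple path whose ends are interior to no head. Any deleted edges on it therefore form entire heads, which belong to earlier times and can be bypassed by induction. This proves the claim.

Thus $\mu(U)\le(5+\beta_{2R})\eps$. For small $\eps$, Lemma \ref{lem:sparse} gives
\begin{equation}\label{eq:small}
\mu(Y)\le2M(5+\beta_{2R})\eps.
\end{equation}

\smallskip\noindent\emph{Step 3: geodesics follow simple paths.}
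Put $c'=q+2\delta+\Delta(2\delta)$.

\begin{claim}
Let $\gamma$ be a simple path in $Z$ from $x\in V$ to $y\in V$, and let $w\in V$ lie on $\gamma$. Then $[\bar x,\bar y]$ passes within $c'$ of the $D$-component of $Y$ containing $\bar w$.
\end{claim}

The path $\gamma$ is a concatenation of arcs, which we identify with their images. Call an arc a \emph{bridge} if its ends lie in different $D$-components of $Y$. Let $e_1,\dots,e_k$ be the bridges of $\gamma$ in order, with $e_j$ going from $C_{j-1}$ to $C_j$. The claim is clear if $k=0$. Otherwise choose $m_j\in e_j$ at distance at least $D/2$ from both $C_{j-1}$ and $C_j$, and put $m_0=\bar x$ and $m_{k+1}=\bar y$.

Travel along $e_j$ from its end $s\in C_j$, and let $u_j^+$ be the first point at distance $q$ from $C_j$. Define $u_j^-$ in the same way from the end in $C_{j-1}$. Then $m_j$ lies between $u_j^-$ and $u_j^+$, at distance at least $D/2-q$ from each, and $d(u_j^\pm,Y)=q$. We show that
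\begin{equation}\label{eq:near}
d(u_j^\pm,[m_j,m_{j\pm1}])\le2\delta.
\end{equation}
By symmetry we consider $u=u_j^+$. Let $s'\in C_j$ be the initial point of $e_{j+1}$, or $s'=\bar y$ if $j=k$. In the geodesic quadrilateral $m_j,s,s',m_{j+1}$, the point $u\in[m_j,s]$ is within $2\delta$ of another side. This side is not $[s,s']$, which lies in $N_c(C_j)$.

Suppose that $j<k$ and that $u$ is within $2\delta$ of a point $v\in[s',m_{j+1}]\subset e_{j+1}$. The triangle formed by $s'$, $v$ and a point of $C_j$ nearest to $v$ is slim, so
\[ [s',v]\subset N_r(C_j)\cup N_{q+3\delta}(v)\subset N_r(Y)\cup N_R(u). \]
In the same way $[s,u]\subset N_r(Y)\cup N_R(u)$. The arcs of $\gamma$ between $e_j$ and $e_{j+1}$ lie in $N_c(C_j)$. So the part of $\gamma$ from $u$ to $v$, which has length at least $q$, is a $Y$-shortcut. This is impossible, and \eqref{eq:near} follows.

By \eqref{eq:near}, both $d(m_j,m_{j\pm1})$ and $(u_j^\pm|m_{j\pm1})_{m_j}$ are at least $D/2-q-2\delta$. Since $(u_j^-|u_j^+)_{m_j}=0$, hyperbolicity and \eqref{eq:D} give $(m_{j-1}|m_{j+1})_{m_j}\le2\delta$. By (LG), the geodesic $[\bar x,\bar y]$ passes within $2\delta+\Delta(2\delta)$ of every $u_j^\pm$, hence within $c'$ of every $C_j$. This proves the claim.

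\smallskip\noindent\emph{Step 4: $Y$ is coarsely dense.}
As $G$ is non-elementary, there are geodesic rays $\sigma_1,\sigma_2,\sigma_3$ from the identity and a constant $b$ with $(\sigma_i(n)|\sigma_j(n))_1\le b$ for all $n$ and $i\ne j$. Given $l$, take $n>l+b+2\delta$. For $o$ outside a set of measure $3(1-\mu(N_l(\bar V)))$, there are $x_1,x_2,x_3\in V$ with $d(\bar x_i,o\sigma_i(n))\le l$, and then
\begin{equation}\label{eq:triple}
(\bar x_i|\bar x_j)_o\le b+2\delta\qquad(i\ne j).
\end{equation}
Since $\bar V$ meets every orbit, $\mu(N_l(\bar V))\to1$. So for almost every $o$ some triple in $V$ satisfies \eqref{eq:triple}.

Let $w$ be the median of such a triple in a finite subtree of $Z$ containing it. Then $w$ is one of the $x_i$ or has degree at least three, so $w\in V$. Let $C$ be the $D$-component of $\bar w$ in $Y$, and put $T=d(o,C)$. By Step 3 each $[\bar x_i,\bar x_j]$ contains a point $p_{ij}\in N_{c'}(C)$. We have
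\[ (p_{ij}|\bar x_i)_o+(p_{ij}|\bar x_j)_o\ge d(o,p_{ij})\ge T-c'. \]
For each pair $\{i,j\}$ select an index whose term is at least $(T-c')/2$. The three pairs cannot all select the same index. So there are $i\ne j$ and $p,p'\in N_{c'}(C)$ such that $(\bar x_i|p)_o$ and $(p'|\bar x_j)_o$ are at least $(T-c')/2$. By Lemma \ref{lem:qc} we have $[p,p']\subset N_{c+c'+2\delta}(C)$, so $(p|p')_o\ge T-c-c'-3\delta$. Therefore
\[ b+2\delta\ge(\bar x_i|\bar x_j)_o\ge\min\{(T-c')/2,\;T-c-c'-3\delta\}-2\delta. \]
This bounds $T$ by a constant $T_0$ independent of $\eps$. Hence $\mu(Y)\ge1/\beta_{T_0}$, which contradicts \eqref{eq:small} for small $\eps$.
\end{proof}

\section{Rank Gradient and Fixed Price}\label{sec:price}

Let $G$ be the fundamental group of a closed complex hyperbolic manifold of complex dimension at least two. It is K\"ahler, hyperbolic and residually finite, and it is not virtually a surface group. Examples with $b_1(G)>0$ exist in every dimension \cite{Ka77}.

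\begin{proposition}
If $b_1(G)>0$, then $G$ has a free profinite action of cost one and a free action of cost greater than one.
\end{proposition}

\begin{proof}
Take an epimorphism $\phi\colon G\to\Z$ and a chain with trivial intersection such that $G_i\le\phi^{-1}(i!\,\Z)$. It does not have $(\tau)$, so its rank gradient vanishes by Corollary \ref{cor:main}(2). By \cite{AN12} the action on $\varprojlim G/G_i$ has cost one. The second action is given by Theorem \ref{thm:cost}.
\end{proof}

Infinite Kazhdan groups have free actions of cost one \cite{HP20}. So do closed hyperbolic $3$-manifold groups, by virtual fibering \cite{Ag13}; see \cite[Section 1.1]{Fr25}. Theorem \ref{thm:cost} thus shows that the latter, and the hyperbolic groups among the former, do not have fixed price.

We return to chains with property $(\tau)$. Suppose that $G$ is as above and has a chain with trivial intersection whose profinite action satisfies (S). By Theorem \ref{thm:S} and \cite{AN12} its rank gradient is positive, although it does not come from a pencil. To remove the hypothesis on $(\tau)$ from Theorem \ref{thm:main}, one would therefore have to show that (S) fails for every such chain, including the congruence chains of arithmetic lattices. We do not know whether it does. A closely related question on profinite actions is raised in \cite{Fr25}.

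\appendix
\section*{Appendix}

We prove here that Bernoulli shifts satisfy (S). The result, and the idea of measuring the information carried by each coordinate in a random order, are due to Fr\k{a}czyk \cite{Fr25}, who obtains more precise statements. Let $G$ be an infinite finitely generated group. Let $\Omega=\{\pm1\}^G$ carry the uniform product measure and the action $(xg)(h)=x(gh)$.

\begin{theorem*}[Fr\k{a}czyk]
The action of $G$ on $\Omega$ satisfies \textup{(S)}.
\end{theorem*}

\begin{proof}
Order $G$ by independent uniform labels $t\in[0,1]^G$. For a set $A$ of positive measure let $\mu_A=\mu(\,\cdot\mid A)$, and for $x\in A$ put
\[ b_A(x,t,g)=\mathbb E_{\mu_A}\big[x(g)\ \big|\ x(h):t(h)<t(g)\big]. \]
Then $b_\Omega=0$ and $b_{Ag}(xg,tg,h)=b_A(x,t,gh)$. Write $\|b\|_B^2=\int_B\int\sum_gb(x,t,g)^2\,dt\,d\mu$.

The relative entropy of two laws on $\{\pm1\}$ with means $m,m'$ is at least $(m-m')^2/2$, and it is at most $m^2$ if $m'=0$. For $B\subset A$, the relative entropy of $\mu_B$ with respect to $\mu_A$ on any finite set of coordinates is at most $\log(\mu(A)/\mu(B))$. Expand it by the chain rule in the order $t$, and let the finite set increase to $G$. Martingale convergence and Fatou's lemma give $\|b_B-b_A\|_B^2\le2\mu(B)\log(\mu(A)/\mu(B))$. So for $B\subset A_1\cap A_2$,
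\begin{equation}\label{eq:upper}
\|b_{A_1}-b_{A_2}\|_B^2\le4\mu(B)\log\frac{\mu(A_1)\mu(A_2)}{\mu(B)^2}.
\end{equation}
In particular $\|b_A\|_A$ is finite. If $A$ depends on finitely many coordinates, the chain rule also gives
\begin{equation}\label{eq:lower}
\|b_A\|_A^2\ge\mu(A)\log(1/\mu(A)).
\end{equation}
For general $A$, approximate it in measure by such sets $A_n$. Then
\[ \|b_{A_n}\|_{A_n}\le\|b_A\|_A+\|b_{A_n}-b_A\|_{A_n\cap A}+\|b_{A_n}-b_\Omega\|_{A_n\setminus A}, \]
and the last two terms tend to zero by \eqref{eq:upper}. So \eqref{eq:lower} holds for all $A$.

Fix $D$ and $\eta$. For $F\subset A$ write $\partial_AF=(N_D(F)\cap A)\setminus F$.

\begin{claim}
There is $\rho>0$ such that, if $0<\mu(A)\le\rho$, the orbits containing a finite nonempty $F\subset A$ with $|\partial_AF|\le\eta|F|$ form a set of positive measure.
\end{claim}

Suppose that almost no orbit contains such a set. By the discrete Cheeger inequality \cite{Do84} there is $\lambda>0$, depending only on $\eta$ and $\beta_D$, such that for almost every $x$ and every square summable function $u$ on $\{g:xg\in A\}$,
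\[ \lambda\sum_{g:\,xg\in A}u(g)^2\le\sum_{|s|\le D}\ \sum_{g:\,xg,\,xgs\in A}(u(g)-u(gs))^2. \]
Apply this to $u(g)=b_{Ag^{-1}}(x,t,1)=b_A(xg,tg,g^{-1})$ and integrate over $(x,t)$. By invariance of the measure we get
\[ \lambda\|b_A\|_A^2\le\sum_{|s|\le D}\|b_A-b_{As^{-1}}\|^2_{A\cap As^{-1}}. \]
By \eqref{eq:upper} each term on the right is at most $8\mu(A)/e$. Together with \eqref{eq:lower} this gives $\lambda\log(1/\mu(A))\le3\beta_D$, which proves the claim.

Now let $\mu(A)\le\rho$. Consider pairs $(U,A')$ of disjoint subsets of $A$ such that the $D$-components of $U$ are finite, $\partial_AU\subset A'$, and $\mu(A')\le\eta\mu(U)$. These conditions pass to increasing unions, so there is a pair that is maximal up to null sets.

Suppose that $A_1=A\setminus(U\cup A')$ has positive measure. By the claim and countability, there are finite sets $F_0\ne\emptyset$ and $F_1$ in $G$ with $|F_1|\le\eta|F_0|$, and a set $E$ of positive measure, such that $xF_0\subset A_1$ and $\partial_{A_1}(xF_0)=xF_1$ for $x\in E$. As the action is free, we can shrink $E$ so that the sets $Eg$, $g\in F_0\cup F_1$, are disjoint. Then $(U\cup EF_0,A'\cup EF_1)$ is a larger pair, a contradiction. Hence $A=U\cup A'$, which is (S).
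\end{proof}

\end{document}
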